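\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Cl}{\operatorname{Cl}}

\title[Stable time-periodic behaviour]{Stable time-translation symmetry breaking in interacting particle systems with positive finite-range rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Physical arguments predict that a noisy lattice system with short-range interactions, evolving in continuous time, can sustain stable oscillations in three or more dimensions, but not in two. We prove the first half of this prediction. For every $d\geq3$ we construct a translation-invariant interacting particle system on $\Z^d$, with finite range and finitely many local states, such that every sufficiently small finite-range perturbation of its rates has time-periodic orbits. Time-translation symmetry is therefore broken on a non-empty open set of strictly positive rates. We also show that the second half fails if the rates may depend on the site: there is a two-state system on $\Z^2$ of range one, with rates bounded away from zero and infinity, that has a non-trivial time-periodic orbit.
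\end{abstract}
\maketitle

\section{Introduction}
An interacting particle system on $\Z^d$ with $q$ local states is a Markov process on $\Omega=\{1,\dots,q\}^{\Z^d}$ whose generator acts on local functions by
\[
\mathscr{L}F(\eta)=\sum_{p\in\Z^d}\sum_{i\neq\eta_p}c_p(\eta,i)\big[F(\eta^{p,i})-F(\eta)\big].
\]
Here $\eta^{p,i}$ is obtained from $\eta$ by putting the state $i$ at the site $p$. Let $(P_t)_{t\geq0}$ be the semigroup. On a finite lattice the law $\nu P_t$ converges as $t\to\infty$. On the infinite lattice it might instead keep oscillating, although the generator has no preferred origin of time. As in \cite{Kop26}, we speak of \emph{time-translation symmetry breaking} if
\begin{enumerate}[\bfseries (TTSB)]
\item there are a probability measure $\nu$ and $T>0$ with $\nu P_T=\nu$ and $\nu P_s\neq\nu$ for $0<s<T$.
\end{enumerate}
For such behaviour to count as a phase of matter, it should occur with short-range interactions, tolerate noise, and survive small changes of the rates.
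\medskip

In discrete time, Toom's theorem \cite{Too80} provides periodic phases with all three properties, see \cite{BGH90,MZYZ23}. In continuous time there is no external clock to lock on to. The phase of the oscillation is a neutral direction, and a perturbation changes the local speed of the dynamics everywhere. Grinstein, Mukamel, Seidin and Bennett \cite{GMSB93} compared the phase to a growing interface and predicted that stable oscillations are possible for $d\geq3$ and impossible for $d\leq2$. For recent simulations see \cite{WY26}.

Most rigorous results concern the negative half. Mountford \cite{Mou95} and Ram\'irez and Varadhan \cite{RV96} excluded \textbf{(TTSB)} for finite-range systems on $\Z$. For $d\leq2$, Jahnel and K\"oppl \cite{JK25} excluded it in the presence of a reversible Gibbs measure. K\"oppl \cite{Kop26} did so for positive rates with a stationary product measure, without assuming reversibility or translation invariance. He presented this as a step towards the conjecture that no short-range system in $d\leq2$ exhibits \textbf{(TTSB)}. Marcovici and Taati \cite{MT26} have since shown that positive finite-range rates with a stationary Bernoulli measure give exponential ergodicity in every dimension.

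On the positive side, Maes and Shlosman \cite{MS11} obtained rotating states for continuous spins. With finitely many local states there are the examples of Jahnel and K\"ulske \cite{JK14} for $d\geq3$ and of K\"oppl and Jahnel \cite{KJ25} for $d\leq2$. Their rates have infinite range and are derived from an equilibrium model with an exact rotation symmetry. We know of no earlier proof, in any dimension, that \textbf{(TTSB)} can survive all small perturbations of the rates, and of no planar example with positive rates of finite range.
\medskip

In this article we supply both. Theorem~\ref{thm:stable} shows that in every dimension $d\geq3$ the rates with \textbf{(TTSB)} contain a whole neighbourhood of a translation-invariant system with positive finite-range rates. Theorem~\ref{thm:plane} gives a planar example that satisfies all the conditions imposed on the rates in \cite{Kop26}. The conjecture is thus false in that generality.

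\subsection*{Organisation of the manuscript}
Section~\ref{sec:results} states the results and Section~\ref{sec:outlook} describes what they leave open. Section~\ref{sec:strategy} explains the strategy. Sections~\ref{sec:noise}--\ref{sec:cables} build the main tool, a cable that transmits the time of a signal with diffusive error. The two theorems are proved in Sections~\ref{sec:space} and~\ref{sec:plane}.

\section{Setting and main results}\label{sec:results}
\subsection{Interacting particle systems}
Rates $c=(c_p(\eta,i))$ have \emph{range} $r$ if $c_p(\eta,i)$ depends only on the states within sup-distance $r$ of $p$. All rates below are uniformly bounded and of finite range. They define a Feller process that can be constructed from Poisson clocks \cite{Lig05,Swa17}. We call the rates \emph{strictly positive} if $\inf c_p(\eta,i)>0$, and we put
\[
\|c-c'\|=\sup|c_p(\eta,i)-c'_p(\eta,i)|.
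\]
The infimum and supremum run over all $p$, $\eta$ and $i\neq\eta_p$. Translation invariance is assumed only where it is mentioned.

\subsection{Time-periodic orbits}
If $\nu$ and $T$ are as in \textbf{(TTSB)}, we call $(\nu P_t)_{t\geq0}$ an \emph{orbit of minimal period} $T$.

\subsection{Main results}
\begin{theorem}\label{thm:stable}
Let $d\geq3$. There are $q<\infty$, translation-invariant rates $c^0$ of finite range $r_0$, and $T_0<\infty$ with the following property. For every $r\geq r_0$ there is $\delta>0$ such that all rates $c$ of range $r$ with $\|c-c^0\|\leq\delta$ have an orbit of minimal period $T$ for every $T\geq T_0$.
\end{theorem}

The perturbation need not respect any symmetry or order, and it may vary from site to site. Adding $\delta/2$ to every rate of $c^0$ gives the following consequence.

\begin{corollary}
For $d\geq3$ there are $q$, $r$ and strictly positive translation-invariant rates $c^*$ of range $r$ such that $\mathbf{(TTSB)}$ holds for all rates of range $r$ in a neighbourhood of $c^*$.
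\end{corollary}

\begin{theorem}\label{thm:plane}
There is a system on $\{0,1\}^{\Z^2}$ with bounded, strictly positive rates of range one that exhibits $\mathbf{(TTSB)}$. Up to translation, its sites use only finitely many different rate functions.
\end{theorem}

These rates satisfy (R1)--(R4) of \cite{Kop26}, so the assumption on the stationary measure cannot be removed from the main theorem there. Together with \cite{Mou95,RV96}, our theorems show that bounded, strictly positive rates of finite range allow \textbf{(TTSB)} if and only if $d\geq2$.

\section{Outlook}\label{sec:outlook}
\subsection{What remains of the planar conjecture}
The rates in Theorem~\ref{thm:plane} are not translation-invariant, and we do not prove that this example is stable. Translation-invariant positive rates on $\Z^2$ are not treated here. By Theorem~\ref{thm:plane}, a proof that they never oscillate would have to use translation invariance in an essential way.

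\subsection{Towards homogeneous oscillations}
The measures constructed for Theorem~\ref{thm:stable} break spatial translation symmetry too. The oscillation lives on a tree that reaches out to infinity, and $q$ is enormous. It would be interesting to find an open set of translation-invariant rates whose periodic measures are translation-invariant, and to treat a natural model such as a driven clock model on $\Z^3$.

\section{Proof strategy}\label{sec:strategy}
\subsection{Driving the system from far away}
We impose a periodic signal on a distant boundary and show that it is still felt near the origin.

\begin{proposition}\label{prop:limit}
Fix rates $c$, a time $T>0$ and a local event $E$. Let $G_H$, $H\geq1$, be finite sets such that each site lies in all but finitely many of them. Let $(\eta^H_t)_{t\in\R}$ evolve with the rates $c$ in $G_H$, given its values outside $G_H$. Suppose that the law of $\eta^H_t$ is $T$-periodic and that
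\begin{equation}\label{eq:contrast}
\Prob(\eta^H_{T/20}\in E)\geq0.9,\qquad \Prob(\eta^H_t\in E)\leq0.1\quad\text{for }T/5\leq t\leq9T/10.
\end{equation}
Then $c$ has an orbit of minimal period $T$.
\end{proposition}
\begin{proof}
Along a subsequence the law of $\eta^H_0$ converges to some $\nu$. By finite speed of propagation and the Feller property, the law of $\eta^H_t$ converges to $\nu P_t$ for each $t\geq0$. Hence $\nu P_T=\nu$, and \eqref{eq:contrast} passes to the limit. The orbit is therefore not constant, and its minimal period is $T/m$ for an integer $m$. If $m\geq2$, then $T/20+(T/m)\Z$ meets $[T/5,9T/10]$, which is impossible.
\end{proof}

\subsection{Transmitting and averaging time}
The signal travels towards the origin along a tree. An edge of length $\Lambda$ adds a timing error, and a vertex reduces the error by combining independent inputs. The central estimate, Proposition~\ref{prop:cable}, says that the delay along an edge is a constant up to an error of about $\Lambda^{1/2}$. The constant depends on the perturbation in an unknown way. On a tree this is harmless, since we can shift the boundary signal of each subtree to compensate.

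Two effects could produce errors of order $\Lambda$. The front of a redundantly encoded signal could become blurred, and the perturbation could make its speed depend on some hidden state that it carries along. Against the first we construct a \emph{decider}, which turns any ambiguous signal into either a definite pulse or nothing. Against the second we occasionally replace the signal by a pulse made from local noise, and show that this erases all memory.

For $d\geq3$ there is enough room to average in space alone. In the plane we must also average over successive periods, which requires tuned delays.

Several ingredients are borrowed. Redundant gates go back to von Neumann \cite{vN56}, their hierarchical use in inhomogeneous media to Cirel'son \cite{Cir78}, and the multiscale classification of faults to G\'acs \cite{Gac01}. Ambiguous signals are treated in the spirit of three-valued circuit analysis \cite{Eic65}, and the decider adapts the phase-king protocol \cite{BGP89}. To make the rates translation-invariant, we generate the layout by a cellular automaton, in the manner of Mozes \cite{Moz89}, and protect it by a variant of the rule of G\'acs and Reif \cite{GR88}. The only substantial result used without proof is Toom's contour bound, Proposition~\ref{prop:toom}.

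\subsection{Constants and conventions}
Put $R=1000$, $f=(13R)^2$ and $n=8f$. A large odd number $A$ and a large multiple $B$ of $10A$, depending only on these, are chosen in Section~\ref{sec:tiles}. Choose an integer $\lambda\geq10$ so large that
\begin{equation}\label{eq:constants}
K=\lambda^4,\quad Q=\lambda^5,\quad N=Q^2,\quad\gamma=10^{-4}/K\qquad\text{satisfy}\qquad3e^{-2N\gamma^2}\leq\gamma/2.
\end{equation}
Put $L=10^4/\gamma$ and $\kappa=10^{-12}\gamma^2/B$. Constants $C,C_0,C_1$ depend only on $d$ and the numbers chosen so far. Next we choose, in this order, $\alpha$ small, $\varepsilon$ small and a large power $M$ of $A$. The noise rate $\beta>0$ is chosen last, small in terms of $M$ and $r$.

The generations of the tree are indexed by $k$, which is always assumed large, independently of $r$ and of the perturbation. Put
\[
j(k)=\lceil10\log k\rceil,\qquad\ell_k=B^{j(k)},\qquad w_k=(AB)^{j(k)}.
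\]
Then $\ell_k$ and $w_k$ are polynomially bounded, $2^{j(k)}\geq k^6$ and $j(k+1)\leq j(k)+1$. An event is \emph{negligible} if its probability is at most $e^{-ak^5}$ for some $a>0$ independent of $k$. A union of $e^{O(k^2)}$ such events is negligible.

\section{Circuits and faults}\label{sec:noise}
\subsection{Circuits}
Write sites as $(x,y)$ or $(x,y,z)$. If $d>3$, the circuits lie in the slice where the other coordinates vanish. Every site carries a bit, and signals move to the right, that is, towards larger $x$. The \emph{position} of a site is $u=(x+1)/M$, and its \emph{local time} is $t-u$. Times of signals are always local times.

The \emph{instruction} of a site $(x,y)$ consists of some inputs among $(x-1,y)$ and $(x-1,y\pm1)$, a Boolean function of their bits, and a delay $s$. A clock rings at rate $M$, and each ring is \emph{accepted} with probability $1/(1+s)$. At an accepted ring the bit is replaced by the value of the function. There are three special instructions.
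\begin{itemize}
\item A \emph{blank} site has no input and sets its bit to $0$ at each ring.
\item A \emph{coin} has no input. At each ring it sets its bit to $1$ with probability $M^{-2}$ and to $0$ otherwise.
\item A \emph{sticky} site has one input and $s=1/2$. It copies the input at accepted rings. At the other rings it takes the maximum of its bit and the input.
\end{itemize}

Our circuits are made of \emph{tiles}. The tile $(X,Y)$ has one output and may read the outputs of the tiles $(X-1,Y)$ and $(X-1,Y\pm1)$. Its \emph{type} is one of the following: \emph{Boolean}, with a function $g$ of its inputs and a delay $s\in\{0,\frac1{100},1\}$; \emph{decider}, with the single input $(X-1,Y)$; \emph{source}, with no input; or \emph{blank}. Blank tiles are never read. A \emph{wire} is a chain of identity tiles, of delay $0$ unless stated otherwise.

A tile of \emph{level} $0$ is the square $M(X,Y)+[0,M)^2$, with output site $(MX+M-1,MY)$. For a Boolean tile, a straight chain of $M-1$ copying sites leads from each input to the output site, which applies $g$. All these sites have delay $s$. Diagonal chains cross without sharing a site because $M$ is odd. A decider is a horizontal chain of $M$ sticky sites, and the output site of a source is a coin. All other sites are blank.

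For $d\geq3$ we draw one planar circuit on each of several \emph{sheets} $z=z(x)$, where $z(\cdot)$ has increments $0$ or $-1$. A site reads its inputs in its own sheet. The exception is a \emph{junction}, where $Q$ sheets at consecutive heights end and a single sheet continues. There each input is read from a prescribed one of the $Q$ sheets. Sites off the sheets are blank.

\subsection{The dynamics}\label{sec:dynamics}
For $d=2$ the instructions are built into the rates. In addition each bit flips at the times of a Poisson process of rate $\beta$, called \emph{marks}.

For $d\geq3$ the instructions are stored in the configuration. Let
\[
V=\{(1,0),(0,1),(1,1),(1,-1),(1,-A)\}.
\]
A finite-valued pattern $\pi$ on $\Z^2$ is \emph{generated} by a rule $\Phi$ if $\pi(p)=\Phi((\pi(p-v))_{v\in V})$ for all $p$. Lemma~\ref{lem:store} will show that the instruction at $(x,y,z)$ is a fixed function of $\pi(x,y)$ and $\pi'(x,z)$, for patterns generated by two fixed rules $\Phi,\Phi'$.

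Each site has two \emph{registers} besides its bit, whose \emph{right} values are $\pi(x,y)$ and $\pi'(x,z)$. The bit follows the instruction computed from the current registers of its own site. The first register at $(p,z)$ is updated at rate $C_1M$ to the majority of three values:
\begin{equation}\label{eq:majority}
\text{its own value},\qquad\text{the value at }(p,z-1),\qquad\Phi\big(\text{the values at }(p-v,z),\ v\in V\big).
\end{equation}
It stays unchanged if all three differ. The second register is updated in the same way, with $\Phi'$ and with $y$ and $z$ exchanged. This defines translation-invariant rates $c^0$ of range $r_0=\max(A,Q)$.

The non-zero rates of $c^0$ are at least some $c_*>0$. If $\|c-c^0\|\leq\delta\leq c_*/2$, then $(1+2\delta/c_*)c-c^0$ is non-negative and of order $\delta$. After changing time by a factor of at most $2$, we may thus assume that the perturbation acts through marks of small rate $\beta$ per site. At a mark, the new state of the site is an arbitrary time-independent function of the states within distance $r$ and of a uniform random variable.

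The \emph{noise} consists of all rings and marks, with their auxiliary random variables. Let $G$ be a finite set. Prescribe the states outside $G$ at all times, independently of the noise and with right registers. Then there is almost surely a unique evolution in $G$ defined for all $t\in\R$. Indeed, a suitably ordered sequence of rings first makes all registers right and then overwrites all bits from left to right, and such sequences occur arbitrarily far in the past. We call this evolution a \emph{trajectory with volume} $G$. Bits outside $G$ are $0$ unless stated otherwise.

\subsection{Faulty cells}
A \emph{cell} is the product of a cube of the grid $M\Z^d$ with a time interval $(t-1,t]$, $t\in\Z$. Unless stated otherwise, lengths are measured in cells and in the sup-norm. A cell is \emph{regular} if the following conditions hold.
\begin{enumerate}[(i)]
\item There is no mark within distance $r+C_0$ in space and $5$ in time.
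\item No sequence of rings at decreasing times within $5$ of the cell, starting within $r_0$ sites of it and making steps of at most $r_0$ sites, reaches distance $C_0-1$.
\item (For $d\geq3$.) Fix either register. Start in the cell at its final time and go back for one unit of time, moving by at most $r_0$ sites whenever this register rings at the current site. Every such path meets at least $4(A+3)M$ of these rings.
\item Follow any route of at most $2M$ sites along the circuit, forwards or backwards, from any point of the cell. The time needed to meet an accepted ring at each site in turn is within $\kappa/2$ of its mean. The same holds if all rings at sticky sites count as accepted.
\end{enumerate}
Choose $C_1$ and then $C_0$ large. The probability that (ii)--(iv) hold then tends to one as $M\to\infty$. For (ii) and (iii) this is a first-moment bound: with $D=(2r_0+1)^d$, the expected numbers of offending paths from one site are at most
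\[
\sum_{m\geq(C_0-3)M/r_0}\frac{(11D(2C_1+1)M)^m}{m!}\qquad\text{and}\qquad\sum_{m<4(A+3)M}e^{-C_1M}\frac{(DC_1M)^m}{m!}.
\]
For (iv), there are boundedly many maximal routes from each site. Arrival times are monotone in the starting time, so it suffices to apply a Chernoff bound at a finite grid of starting times.

The conjunction of (ii)--(iv) has a range of dependence that does not depend on $M$. Condition (i) is also finitely dependent, and its probability tends to one as $\beta\to0$. Our choice of $M$ and $\beta$ therefore ensures that, for each finite set $\Gamma$ of cells,
\begin{equation}\label{eq:irregular}
\Prob(\text{all cells of $\Gamma$ are irregular})\leq\varepsilon^{|\Gamma|}.
\end{equation}

\begin{proposition}[Toom]\label{prop:toom}
Let $L_1,L_2,L_3$ be linear forms on $\R^d$ with sum zero, and let $a_1+a_2+a_3>0$ and $C_0<\infty$. There is $\chi>0$ with the following property. Let $E,F\subset\Z^d\times\Z$, with $E$ bounded below in time. Suppose that for each $(p,t)\in E\setminus F$ and each $i$ there is $(p',t-1)\in E$ with $|p'-p|\leq C_0$ and $L_i(p'-p)\geq a_i$. Then every point of $E$ lies in a finite connected set $\Gamma$ with $|\Gamma\cap F|\geq\chi|\Gamma|$.
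\end{proposition}

This is the combinatorial core of the stability theorem in \cite{Too80}; a detailed account is in \cite{SST}. In that language, $E$ lies in the zero set of the maximal trajectory of a monotone automaton with defects $F$ and edge speeds at least $a_i$. The set $\Gamma$ is a Toom contour with its edges filled in. Its sinks are distinct points of $F$, and its number of edges is at most a constant times its number of sinks.

Call a finite connected set of cells \emph{heavy} if at least a fraction $\chi$ of it is irregular. Here $\chi>0$ is the constant found in the next proof. A cell is \emph{faulty} if it lies in a heavy set. In particular, irregular cells are faulty. A set of cells is \emph{thin} if, for every $s$, each cube of side $s$ contains at most $s$ of them.

\begin{lemma}\label{lem:faulty}
In any trajectory, wrong registers occur only in faulty cells. Every finite thin set $S$ satisfies $\Prob(\text{all cells of $S$ are faulty})\leq\varepsilon_1^{|S|}$, where $\varepsilon_1\to0$ as $\varepsilon\to0$.
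\end{lemma}
\begin{proof}
Consider the first register; the second is symmetric. Let $E$ be the set of cells in which it is wrong somewhere at the final time, and let $F$ be the set of irregular cells. We may discard everything before an integer time at which all registers are right.

If a register is wrong after a ring, two of the three values in \eqref{eq:majority} were wrong. Thus every pair of them contains a wrong one. Put $L_1=(A+1)x+y$, $L_2=z$ and $L_3=-L_1-L_2$. Using the three pairs, we can trace the error back so that $L_1$ is unchanged, or so that $L_2$ is unchanged, or so that $L_3$ increases by at least one. Do this for one unit of time from a regular cell. Rounding to cells changes each form by at most $A+3$. By (i)--(iii), Proposition~\ref{prop:toom} applies with $a_1=a_2=-(A+3)$ and $a_3=3(A+3)$. A wrong register at an intermediate time of a regular cell can be traced to a point of $E$ within distance $C_0$. After decreasing $\chi$, the first claim follows.

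Suppose all cells of $S$ are faulty, and pick a heavy set through each. Going through these sets in order of decreasing size, keep those that are disjoint from all sets kept so far. Every cell of $S$ is within distance $2|\Gamma|$ of the base cell of some kept set $\Gamma$. By thinness, the union of the kept sets has size $m\geq|S|/5$. Each of its components meets $S$, and it contains at least $\chi m$ irregular cells. By \eqref{eq:irregular} the probability is at most $2^{|S|}\sum_{m\geq|S|/5}C^m\varepsilon^{\chi m}$.
\end{proof}

The \emph{$j$-distance} is the sup-distance in space and local time, in which the $y$-coordinate is measured in units of $A^j$ cells and all others in units of $B^j$ cells. A cell is \emph{$0$-bad} if it is faulty. It is \emph{$(j+1)$-bad} if it is $j$-bad and there is another $j$-bad cell at $j$-distance more than $10R$ and at $(j+1)$-distance at most $2R$.

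A cell is \emph{$\ell$-typical} if no finite connected set $\Gamma$ containing it has more than $\alpha(|\Gamma|+\ell)$ irregular cells, or a thin subset of more than $\alpha(|\Gamma|+\ell)$ faulty cells. We take $\alpha\leq\chi/2$, so heavy sets through an $\ell$-typical cell have at most $\ell$ cells.

\begin{lemma}\label{lem:bad}
A given cell is $j$-bad with probability at most $e^{-2^j}$. It fails to be $\ell$-typical with probability at most $e^{-\ell}$.
\end{lemma}
\begin{proof}
Unfolding the definition of a $j$-bad cell gives a binary tree with $2^j$ faulty leaves. The leaves of a subtree of height $i$ are within $i$-distance $3R$ of its root. Hence leaves of different subtrees of height $i$ are more than $A^i$ apart. A cube of side $s\in(A^{i-1},A^i]$ thus contains at most $2^i\leq s$ leaves, so the leaves form a thin set. The number of possible trees is at most $\prod_{i=1}^j(CB^i)^{(d+1)2^{j-i}}\leq C^{2^j}$, and Lemma~\ref{lem:faulty} gives the first bound. The second probability is at most $2\sum_{m\geq1}C^m\max(\varepsilon,\varepsilon_1)^{\alpha(m+\ell)}$.
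\end{proof}

Consequently, outside a negligible event, a given set of $e^{O(k^2)}$ cells contains only $\ell_k$-typical cells and no $j(k)$-bad cell. We use this without further comment.

\subsection{Disagreement paths}
Suppose two trajectories evolve with the same noise in some space-time region. If they differ at a point of the region, the difference can be traced back in time. It stays at its site, or moves by at most $r_0$ sites at a ring, or by at most $r$ sites at a mark. We fill in jumps at marks by straight segments, which pass only through irregular cells. The resulting \emph{disagreement path} continues until it leaves the region.

In cells that are not faulty, such a path follows the circuit backwards. In faulty cells it may go in any direction. The next lemma limits the effect of this.

\begin{lemma}\label{lem:paths}
Let $\ell$ be large and consider a disagreement path that starts in an $\ell$-typical cell.
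\begin{enumerate}[\rm(a)]
\item After time $s$ its position has decreased by at least $s/3-\ell/10$ and at most $(1+2\kappa)s+\ell/10$.
\item If it starts with a jump or on a blank site, then it lands on a non-blank site, or ends, before it has moved a distance $\ell/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be the set of cells visited up to time $s$. Once the path meets a regular cell, it stays within distance $C_0$ for the rest of that time layer. So each layer contains at most $C$ regular cells of $\Gamma$. Typicality gives $|\Gamma|\leq C(s+\ell)$, and $\Gamma$ has at most $C\alpha(s+\ell)$ irregular cells.

Call a layer exceptional if it is the first or the last, or if the path meets a faulty cell in it. Cells in distinct layers form a thin set, so there are at most $C\alpha(s+\ell)$ exceptional layers. Together they contain at most $C\alpha(s+\ell)$ cells of $\Gamma$. In every other layer the path follows the circuit, and by (iv) its position decreases by an amount in $[\frac12-\kappa,1+\kappa]$. At sticky sites we use here that the path lies between the two routes in (iv). For small $\alpha$ this proves (a). A layer spent on blank sites is exceptional, again by (iv), and (b) follows.
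\end{proof}

\section{Reliable tiles}\label{sec:tiles}
\subsection{The hierarchy}
A tile of level $j+1$ is a rectangle of $B$ columns and $A$ rows of level-$j$ tiles. It is implemented by a network of level-$j$ tiles, its \emph{gadget}. Its output \emph{port} consists of $n$ level-$j$ ports, called \emph{lines}, in fixed, well separated rows of its last column. A level-$0$ port is an output site. Each gadget is divided into \emph{processors}. A processor consists of some gates and of the wires that deliver its result. Each line is produced by its own output processor.

Adjacent wires can be swapped in one column. Hence any finite acyclic network can be drawn with tiles, given enough rows and columns. In the first columns, a fixed wiring of period $A$ gives each tile private copies of the lines of its three possible inputs. Copies that are not needed are left blank. The rest of a gadget stays in its own rectangle and is padded with wires. The gadgets below have bounded width and length at most $B/5+C$, with $C$ independent of $B$. So they fit if first $A$ and then $B$ is large. Each level-$j$ tile belongs to at most one processor.

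A level-$j$ tile is \emph{sound} at time $t$ if there is no $j$-bad cell within $j$-distance $R$ of its corner at local time $t$. A line of a level-$(j+1)$ port is \emph{tainted} at $t$ if a tile of its processor is unsound at some time within $4B^{j+1}$ of $t$.

A level-$0$ port \emph{shows} $b$ at time $t$ if its bit is $b$. A higher port shows $b$ at $t$ if all lines that are untainted at $t$ show $b$. A port may show neither value. It is \emph{active} if it does not show $0$. A level-$j$ port has a \emph{pulse} at $t$ if it shows $1$ on the interval of length $B^j/50$ centred at $t$. Lines whose bits are prescribed from outside are never tainted.

We also say that a port \emph{decodes} to the iterated majority of its bits. This is always defined and does not refer to the faults. If a sound tile shows $b$, it decodes to $b$.

Suppose a level-$(j+1)$ tile is sound at $t$. Then the $j$-bad cells within $(j+1)$-distance $R$ have $j$-diameter at most $10R$. We call them the \emph{burst}. Call a processor of the gadget \emph{good} if, at all times within $2B^{j+1}$ of $t$, its tiles are sound and the input line it reads, if any, is untainted. The burst makes at most $f$ tiles of this gadget and of its input gadgets unsound. Hence
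\begin{equation}\label{eq:good}
\text{all but at most $f$ processors are good.}
\end{equation}
An output line that is untainted at some time within $B^{j+1}$ of $t$ has a good processor.

\subsection{Boolean tiles}
The gadget of a Boolean tile $(g,s)$ has one processor for each input line, which delivers that line to all output processors. Each output processor computes the majority of every input port with AND and OR gates and then applies $g$ in a single tile. All tiles of the gadget have delay $s$.

\begin{lemma}\label{lem:boolean}
Let a Boolean tile $(g,s)$ of level $j$ be sound at $t$, and put $\ell=B^j$. Suppose that some of its inputs show constant values on $t-s\ell+[-\kappa\ell,\kappa\ell]$ and that these values force $g=b$. Then its port shows $b$ at $t$.
\end{lemma}
\begin{proof}
At level $0$ this is condition (iv), since nearby there are no marks and no wrong registers. For the step from $j$ to $j+1$, fix a good output processor. By \eqref{eq:good}, it receives at least $n-f>n/2$ correct lines from each of the given inputs, and these force its majority circuits. Each of the $B$ columns shifts the relevant time interval by $sB^j$ and shortens it by $\kappa B^j$ at each end. So its line shows $b$ at $t$.
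\end{proof}

Measure time in units of $\ell$. For an integer $b\geq2$, the \emph{stretcher} $\St_b$ applies the operation $x\mapsto x\vee x(\cdot-\frac1{100})$ two hundred times and then $x\mapsto x\vee x(\cdot-1)$ another $b-2$ times. It has two rows and at most $2b+400$ columns. Suppose its tiles are sound and put $e=\kappa(2b+400)$. By Lemma~\ref{lem:boolean}, a pulse at $t$ makes the output show $1$ on $[t+e,t+b-e]$. The output is active at $t$ only if the input is active somewhere in $[t-b-e,t+e]$.

\subsection{Deciders}
\begin{lemma}\label{lem:decider}
There is a gadget for deciders such that the following holds for an arbitrary input. Let a level-$j$ decider be sound at $t$, and put $I=[t-B^j,t+B^j]$.
\begin{enumerate}[\rm(a)]
\item If the input shows $0$ on $I$, the output shows $0$ at $t$.
\item If the input has a pulse at $t$, or the output is active at $t$, then the output shows $1$ on a subinterval of $I$ of length $B^j/25$.
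\end{enumerate}
\end{lemma}
The interval in (b) is twice as long as a pulse. It still contains a pulse after passing through $1/(100\kappa)$ sound identity tiles.

\begin{proof}
At level $0$ the chain of sticky sites is additive. Its ones are the union of the descendants of those rings at the first site at which the input was $1$. The descendants of one ring, at local time $t_0$, form an interval of sites. Its right end advances at all rings and its left end at accepted rings. By (iv), either this interval dies before reaching the output, or it covers the output during a time interval whose ends are within $\kappa$ of $t_0$ and $t_0+\frac12$. Moreover, the chain dominates a copying chain of delay $0$, so an input pulse reaches the output. This proves the lemma for $j=0$.

For the induction step, measure time in units of $B^j$, and recall that $\kappa B$ is tiny. For $a\geq10$, a \emph{vote} $\mathsf V(m,a)$ applies $\St_{2a+4}$ to each input, tests with AND and OR gates whether at least $m$ of the results equal $1$, and ends with a level-$j$ decider. A sound vote has two properties.
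\begin{itemize}
\item If $m$ inputs have a pulse within $a$ of $t$, the output has a pulse within $3a$ of $t$.
\item If the output is active at $t$, then it has a pulse within $2$ of $t$, and $m$ inputs are active within $3a$ of $t$.
\end{itemize}
The gadget first passes each input line through a decider, using one processor per line. It then performs $f+1$ rounds. A round of radius $a$ turns signals $x_1,\dots,x_n$ into signals $x_1',\dots,x_n'$. One processor, the king, computes $x^*=\mathsf V(4f,10a)(x_1,\dots,x_n)$. For each $i$, another processor computes
\begin{gather*}
x_i^+=\mathsf V(6f,a)(x_1,\dots,x_n),\qquad x_i^-=\mathsf V(2f,100a)(x_1,\dots,x_n),\\
x_i'=\mathsf V(2,1000a)(x_i^+,x^*,x_i^-).
\end{gather*}
The first radius is $10$, and each radius is $10^4$ times the previous one. The processors of the last round apply $\St_{B/10}$ to $x_i'$ and serve as output processors.

Call a signal good if its processor is good. Every active time of a good signal is within $2$ of a pulse. Each round has the following three properties.
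\begin{enumerate}[(1)]
\item If all good $x_i$ have a pulse within $a$ of $s$, all good $x_i'$ have a pulse within $10^4a$ of $s$.
\item If a good $x_i'$ is active at $s$, some good input is active within $10^4a$ of $s$.
\item If the king is good and a good $x_i'$ is active at $s$, all good outputs have a pulse within $10^4a$ of $s$.
\end{enumerate}
For (1), there are at least $7f$ good inputs, so both $x_i^+$ and $x_i^-$ have pulses. For (2), one of $x_i^\pm$ is active, so at least $2f>f$ inputs are active.

For (3), either $x_i^+$ or $x^*$ is active at a time $s'$ within $3000a$ of $s$. In the first case $5f$ good inputs have pulses within $10a$ of $s'$, so $x^*$ has a pulse within $30a$ of $s'$. In the second case $x^*$ has a pulse within $2$ of $s'$, and $3f$ good inputs have pulses within $100a$ of $s'$. In both cases $x^*$ and all good signals $x_{i'}^-$ have pulses within $300a$ of $s'$. Hence all good outputs have pulses within $3000a$ of $s'$.

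Now (a) follows from (2). If the input has a pulse at $t$, then by (1) all good signals of the last round have pulses within $C$ of $t$, where $C$ does not depend on $B$. If instead the output is active at $t$, a good signal of the last round is active within $B/10+1$ of $t$. By \eqref{eq:good} some round has a good king. Go back to that round by (2), apply (3), and go forward by (1). In either case all good signals of the last round have pulses within $C$ of one time $s$ with $|s-t|\leq B/10+C$. After the final stretchers they all show $1$ on $[s+C+1,s+B/10-C-1]$. For large $B$ this proves (b).
\end{proof}

\subsection{Sources}
Inside a source of level $j=j(k)$ we use two gadgets. Put $i=\lfloor\sqrt j\rfloor$. At levels $1,\dots,i$, a source consists of $n$ sources of the previous level, each in its own processor, and each output processor takes their majority. At levels above $i$, it consists of one source of the previous level, followed by $\St_{B/10}$ and copied to all lines.

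\begin{lemma}\label{lem:source}
Let $\ell=\ell_k$ and consider a source of level $j(k)$. There is an event of probability at least $\rho_k=e^{-o(k)}$ on which the source shows $0$ on $[-L\ell,2L\ell]$ and has a pulse within $\ell$ of $3L\ell$, provided the cells within $j(k)$-distance $6L$ are $\ell$-typical. The event depends only on the noise within time $20L\ell$ of the local time $0$ of the source.
\end{lemma}
\begin{proof}
We intersect three events. The first is that there is no $i$-bad cell within $j$-distance $5L$, when only heavy sets of at most $\ell$ cells are counted. Under the proviso this restriction makes no difference. All tiles of level at least $i$ in the source are then sound at the relevant times. By Lemma~\ref{lem:bad} this event fails with probability at most $C^je^{-2^i}=o(1)$.

Call a level-$0$ source \emph{loud} at $t$ if its coin gives $1$ within time $1$ of $t$. For $l<i$, call a level-$(l+1)$ source loud at $t$ if two of its $n$ sources are loud within $B^{l+1}$ of $t$. By \eqref{eq:good} and induction, a sound source that is not loud shows $0$. Let $p_l$ be the probability that a level-$l$ source is loud somewhere in a given interval of length $B^l$. Then $p_0\leq3/M$ and $p_{l+1}\leq(3nBp_l)^2$, so $p_i\leq e^{-2^i}$. The second event is that the level-$i$ source is not loud during $[-(L+1)\ell,(2L+1)\ell]$. It also has probability $1-o(1)$.

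The third event is that all tosses of the $n^i$ coins within time $3B^i$ of $3L\ell$ give $1$. By \eqref{eq:good} and induction, the level-$i$ source then shows $1$ within $B^i$ of $3L\ell$. With probability at least $0.9$ there are at most $60M(nB)^i$ such tosses. Their outcomes are independent of their number and of the first two events. So the intersection has probability at least $\frac12M^{-120M(nB)^i}$. This is $e^{-o(k)}$, because $i=O(\sqrt{\log k})$. The stretchers at the levels above $i$ carry the silence and the pulse up to level $j$, and they move times by less than $\ell$ in total.
\end{proof}

As for deciders, the pulse obtained here lies in an interval of length $\ell/25$ on which the source shows $1$.

\subsection{Constant signals block disagreement}
Two ports that show the same value may still differ in many bits. Such differences do not travel.

\begin{lemma}\label{lem:block}
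Let two trajectories have the same noise and the same faulty cells near a point $p$, and let no $j$-bad cell lie within $j$-distance $2R$ of $p$. Suppose that each non-blank level-$j$ tile within $j$-distance $110$ of $p$ is Boolean with delay $0$. Suppose also that each of its inputs shows one constant value, the same in both trajectories, at all local times within $110B^j$ of that of $p$. Then no disagreement path through $p$ reaches $j$-distance $100$ from $p$.
\end{lemma}
\begin{proof}
For $j=0$ the path follows the circuit. Within two columns it would reach an input of a tile, where the trajectories agree.

For the step to $j+1$, suppose such a path exists. The burst has $(j+1)$-diameter less than $1$. So the path contains a point $p'$ at $(j+1)$-distance at most $50$ from $p$ and at least $20$ from the burst. Near $p'$ all level-$j$ tiles are sound and no input line is tainted. All input lines of the gadgets near $p'$ therefore show the given values. By Lemma~\ref{lem:boolean}, every input of every level-$j$ tile near $p'$ shows a constant value, common to both trajectories. The hypothesis thus holds at level $j$ around $p'$. But from $p'$ the path travels a $j$-distance of at least $50A$, a contradiction.
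\end{proof}

\section{Cables}\label{sec:cables}
In this section all tiles have level $j(k)$, and $\ell=\ell_k$. A \emph{blip} is a cluster of active times of diameter at most $L\ell/100$ that contains a pulse. Its \emph{time} is the first moment in it at which the port decodes to $1$. A \emph{train} is a signal whose active times consist of separate blips.

\subsection{Cleaners and repeaters}
In this subsection the unit of time is $\ell$, and all tiles are assumed sound at the times concerned.

\begin{lemma}\label{lem:cleaner}
For every integer $U\geq100/\gamma$ there is a circuit $\Cl_U$ of bounded width and at most $4U$ columns with the following properties.
\begin{enumerate}[\rm(a)]
\item For any input, the output is a train with gaps at least $3U/4$. It is active only within $3\gamma U$ of active times of the input.
\item If the input shows $0$ on $[a-2U,a]$ and has a pulse at $b>a$, the output has a blip in $[a-3\gamma U,b+3\gamma U]$.
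\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mathsf D$ for a decider and put $v=\lceil\gamma U\rceil$. Consider the circuit
\[
x\longmapsto\mathsf D\Big(\St_v(\mathsf Dx)\wedge\neg\St_U(\mathsf Dx)(\cdot-v)\Big).
\]
It has at most $3U$ columns, so its Boolean tiles blur times by at most $e=3\kappa U\leq v/10$.

If the conjunction is active at $t$, then $\mathsf Dx$ has a pulse in $[t-v-e-1,t+e+1]$. Its second term then forces it to show $0$ on $[t+v+2e+1,t+U-2e-1]$. Consequently no two active times of the output are at a distance in $[2v,U-v]$. Each of them is within $1$ of a pulse and within $2v$ of an active time of the input.

In the situation of (b), let $a'\in[a-1,b+1]$ be the beginning of the activity of $\mathsf Dx$ after the silent interval. Then $\mathsf Dx$ has a pulse in $[a',a'+2]$, and the conjunction has a pulse at $a'+v/2$. So the output has a cluster of active times in $[a-2v,b+2v]$.

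We have obtained clusters of diameter at most $2v$. Apply the same construction with $8v$ in place of $U$, and put $v'=\lceil8\gamma v\rceil$. By the two preceding paragraphs, each cluster is replaced by exactly one cluster of diameter at most $2v'$, within distance $2v'$ of it. Repeat this as long as $v'\geq100$. The final diameter is at most $25/\gamma=L/400$. The lengths and displacements decrease geometrically, which gives the stated bounds.
\end{proof}

A \emph{barrier} is a stretch of $300$ columns that contains only wires. A \emph{repeater} consists of the following parts, from left to right.
\begin{enumerate}[(1)]
\item A wire of $10^4L$ columns.
\item A circuit that turns the signal $x$ into $x_1=\St_{5L}(x)$ and $x_2=x(\cdot-5L)$.
\item A first barrier.
\item A source, with output $x_3$, and gates that compute $x_4=(x_1\wedge x_3)\vee x_2$.
\item A second barrier, the cleaner $\Cl_{20L}$ applied to $x_4$, and a third barrier.
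\item A wire of $10^4L$ columns, whose last tile may move up or down by one row.
\end{enumerate}
In a \emph{slow} repeater, $20L$ consecutive tiles of the last wire have delay $1$. The long wires are themselves made of barriers, so the middle columns of successive barriers are less than $100L$ apart. A \emph{cable} is a chain of repeaters.

The output of a repeater is active only within $30L$ of an active time of the input. Let the input have a blip within $1$ of time $0$ and no other activity within $100L$. Then $x_4$ has a pulse, and its activity is confined to $[-0.1L,5.1L]$. By Lemma~\ref{lem:cleaner} the output has exactly one corresponding blip. It lies in $[-L,6L]$, or in $[19L,26L]$ if the repeater is slow.

\subsection{The delay of a cable}
From now on times and lengths are again measured in cells. The subscripts of $\St$ and $\Cl$ are given in these units and rounded to multiples of $\ell$. We always assume that, in the columns of a cable, the rest of the circuit is at distance at least $R\ell$. Trajectories have volumes that contain the $2\ell$-neighbourhood of the cable to the right of its input.

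\begin{proposition}\label{prop:cable}
For a cable of length $\Lambda\leq e^{O(k^2)}$ there is a number $\Delta$, depending only on the cable and the rates, with the following property. For each trajectory and each integer $t_0$ there is, on an enlarged probability space, a centred random variable $\xi$ with $|\xi|\leq\Lambda$ such that, outside a negligible event:
\begin{enumerate}[\rm(a)]
\item $|\xi|\leq\Lambda^{1/2}e^{o(k)}$;
\item if the activity of the input in $t_0+[-3\Lambda,3\Lambda]$ is a single blip, at a time $t\in[t_0,t_0+\Lambda]$, then the activity of the output in $t_0+[-2\Lambda,2\Lambda]$ is a single blip, at a time within $e^{o(k)}$ of $t+\Delta+\xi$.
\end{enumerate}
If $d=2$, the variables $\xi$ for values of $t_0$ more than $3\Lambda$ apart can be taken independent of each other and of everything upstream of the cable.
\end{proposition}
\begin{proof}
\emph{Step 1: stopping times.} Let port $m$ be the input of repeater $m=0,1,\dots$, and let $u_m$ be its position. Let $\tau_0$ be the first time from $t_0$ on at which port $0$ decodes to $1$, rounded up to an integer and capped at $t_0+\Lambda$. Let $\tau_{m+1}$ be the first time from $\tau_m-2L\ell$ on at which port $m+1$ decodes to $1$, rounded up and capped at $\tau_m+30L\ell$. Put $D_m=\tau_{m+1}-\tau_m$. Under the hypothesis of (b), and outside a negligible event, the $\tau_m$ follow the blip, and it remains isolated by more than $1000L\ell$.

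The physical times $S_m=\tau_m+u_m$ are increasing stopping times. Let $\omega_m$ be the noise between $S_m$ and $S_{m+1}$, shifted to start at time $0$ and continued by independent noise. By the strong Markov property, the $\omega_m$ are independent copies of the noise on $[0,\infty)$. Let $\mathcal E_m$ be the event of Lemma~\ref{lem:source} for the source of repeater $m$, with times counted from $\tau_m$. Because of the two long wires, it concerns only times between $S_m$ and $S_{m+1}$. So it is an event for $\omega_m$, of probability at least $\rho_k$.

\emph{Step 2: loss of memory.} Consider two trajectories in which an isolated blip is followed in this way. Shift one of them by an integer so that their times $\tau_m$ agree. Suppose that they have the same noise after $S_m$ and that $\mathcal E_m$ occurs. We claim that, outside the negligible events of the two trajectories, all their later times $\tau_{m'}$ agree.

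If not, consider the first port at which these times differ. Some bit of that port differs at a time close to the blips. Follow the disagreement path from there. By Lemma~\ref{lem:paths} it moves to the left and stays within distance $\ell$ of the cable. Heavy sets have at most $\ell$ cells, so the two trajectories have the same faulty cells from time $S_m+2\ell$ on. By Lemma~\ref{lem:block}, the path can pass the middle of a barrier only within local time $111\ell$ of an active time of one of the trajectories. Between successive barriers its local time changes by less than $201L\ell$, by Lemma~\ref{lem:paths}. Hence it stays with the blips. In particular, by part (1) of the repeater, it crosses the first barrier of repeater $m$ at a physical time later than $S_m+9000L\ell$.

Measure local times from $\tau_m$, in units of $\ell$. On $\mathcal E_m$ and in both trajectories, $x_4$ shows $0$ until $1.99L$ and has a pulse before $3.01L$. The blip leaving the cleaner therefore lies in $[1.8L,3.2L]$. So the path passes the third barrier no later than $3.2L+111$. By the upper bound in Lemma~\ref{lem:paths}(a), it passes the second barrier no later than $3.3L$. It cannot do so before $1.9L$, since $x_4$ shows $0$ there. It thus passes the first barrier at a time in $[1.8L,3.4L]$. But throughout $[L,4L]$ the signal $x_1$ shows $1$ and $x_2$ shows $0$, in both trajectories. This contradicts Lemma~\ref{lem:block} and proves the claim.

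\emph{Step 3: comparison with standard blips.} Put $m_0=\lceil k^5/\rho_k\rceil=e^{o(k)}$. For each $m\geq m_0$ construct an auxiliary trajectory in the $2\ell$-neighbourhood of the cable. All bits of its input port are prescribed to be $1$ on $[0,\ell]$ and $0$ otherwise. Drive it by independent noise until its stopping time at port $m-m_0$. Then drive it by $\omega_{m-m_0},\dots,\omega_m$ in turn, each up to its own next stopping time, and afterwards by independent noise. Its noise is Poisson, by the strong Markov property. Let $\widetilde D_m$ be its increment in repeater $m$, and put
\[
\Delta=\sum_{m\geq m_0}\E\widetilde D_m,\qquad\xi=\sum_{m\geq m_0}\widetilde D_m-\Delta.
\]
The sequence $(\widetilde D_m)$ is $m_0$-dependent and bounded by $30L\ell$. Its law does not depend on the given trajectory. Hoeffding's inequality in each residue class modulo $m_0+1$ gives (a).

Outside a negligible event, for every $m\geq m_0$ some $\mathcal E_{m'}$ with $m-m_0\leq m'\leq m$ occurs. Modify the $m$-th auxiliary trajectory by using, from its stopping time at port $m'$ on, the actual noise after $S_{m'}$. This is again a trajectory with Poisson noise. By Step~2 its increments from $m'$ on are $D_{m'},D_{m'+1},\dots$. It therefore uses exactly the same pieces of noise as the unmodified one up to port $m+1$, and $\widetilde D_m=D_m$. The first $m_0$ increments contribute at most $e^{o(k)}$, and (b) follows.

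If $d=2$, marks do not read other sites. So $\xi$ depends only on the auxiliary noise and on the restrictions of the $\omega_m$ to the sites of the cable. Condition on everything upstream. The noise on the cable is still Poisson, and the stopping times for the different $t_0$ lie in disjoint intervals. The strong Markov property gives the last assertion.
\end{proof}

\begin{corollary}\label{cor:train}
Let $P\geq e^k$ and $\Lambda\leq e^{-k}P^{3/2}\leq e^{O(k^2)}$. Suppose that the input of a cable of length $\Lambda$ is a train with gaps at least $P/10$ during a given interval of length $e^{O(k^2)}$. Then, outside a negligible event and except within $10\Lambda$ of the ends of the interval, the output is the same train delayed by a deterministic amount. The error for each blip is at most $(\Lambda+P)P^{-1/2}e^{o(k)}$.
\end{corollary}
\begin{proof}
Cut the cable into at most $1+200\Lambda/P$ segments of length at most $P/100$. Apply Proposition~\ref{prop:cable} to each segment and each integer $t_0$. The accumulated error is $o(P)$, so by induction along the segments the gaps stay above $P/20$.
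\end{proof}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:space}
\subsection{The tree}
Let $T$ be large, define $k_0$ by $K^{k_0}\leq T<K^{k_0+1}$, and put $P_k=TK^{k-k_0}$. For $k\geq k_0$, \emph{stage} $k$ is the slab of positions between $-Q^{k+1}w_{k+1}^2$ and $-Q^kw_k^2$. It is built from tiles of level $j(k)$. At its right end are $N^{k-k_0}$ ports, the \emph{nodes} of depth $k$. They form a square array in the $(y,z)$-plane with spacing $w_k$. Each node is fed, through a gate followed by a cable, by a $Q\times Q$ block of nodes of depth $k+1$, its \emph{children}. If $j(k+1)>j(k)$, the gate reads only the first line of each child. Outside a negligible event this line is untainted.

Write $P=P_k$. From the signals $x_1,\dots,x_N$ of the children, the gate computes
\begin{equation}\label{eq:gate}
X_i=\bigvee_{m=0}^{K-1}\St_{P/10}(x_i)(\cdot-mP),\qquad X=\mathbf 1\Big\{\sum_iX_i>N/2\Big\},
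\end{equation}
and it outputs $\Cl_{P/4}(X)$. The majority is computed with AND and OR gates.

Each $X_i$ is computed at the height of its child. To bring the $X_i$ together, each is copied to $Q$ parallel wires, and the $Q$ sheets of the block descend to a junction. There the $b$-th copy is taken from the $b$-th sheet. The $N$ wires then approach each other within the remaining sheet. The whole gate has length at most $3KP$. So blurring, rounding and the widths of blips change the times in \eqref{eq:gate} by less than $\gamma P$.

After the gates, the cables descend in parallel in the $y$-direction, by one row per repeater, and each stops at its final height. Then the sheets descend to their final heights in the same way. This takes only a small part of the stage. The rest is filled with repeaters and a wire of a bounded number of columns. Different cables, and different gates, stay at distance at least $w_k/2$. The cable length is $Q^ke^{o(k)}$, so by \eqref{eq:constants} Corollary~\ref{cor:train} applies, with error
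\begin{equation}\label{eq:error}
Q^kK^{-k/2}e^{o(k)}=\lambda^{3k}e^{o(k)}=o(P_k).
\end{equation}
By Lemma~\ref{lem:cleaner}(a), each node carries a train outside a negligible event, whatever its children do. Finally, we append $\St_{T/10}$ to the root, the node of depth $k_0$.

\subsection{Subtrees are nearly independent}
Fix $H>k_0$ and cut the tree at the right end of stage $H$. The bits of the nodes of depth $H$, the \emph{leaves}, will be prescribed. Let $v$ be a node of depth $k<H$. Let $G_v$ consist of the sites to the right of the cut that are within distance $2\ell_{k'}$ of the part of its subtree in stage $k'$, for some $k'\geq k$. Let $\eta^v$ be the trajectory with volume $G_v$, in which only the leaves of $v$ receive signals. For siblings, the sets $G_v$ are disjoint.

\begin{lemma}\label{lem:local}
Consider a trajectory whose volume contains $G_v$ and lies to the right of the cut, with the same signals at the leaves of $v$. Outside a negligible event, uniformly in $H$, it agrees with $\eta^v$ at the port $v$ during any given interval of length $e^{O(k)}$.
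\end{lemma}
\begin{proof}
Follow a disagreement path from $v$. By Lemma~\ref{lem:paths}(a), it can be in stage $k'$ only at times within $e^{O(k')}$ of the given interval. Summing Lemma~\ref{lem:bad} over $k'\geq k$, we may assume that all cells near the subtree at those times are $\ell_{k'}$-typical. By Lemma~\ref{lem:paths}, the path cannot leave $G_v$ sideways or to the right, and it cannot stay in $G_v$ forever. So it ends at a prescribed site next to a leaf of $v$. But there the two trajectories agree.
\end{proof}

\subsection{Choosing the boundary signal}
A port of depth $k$ is \emph{punctual at $t$ with tolerance $b$} if the times in $t+[-P_k/2,P_k/2]$ at which it decodes to $1$ form a non-empty subset of $t+[-b,b]$ of diameter at most $L\ell_k$.

\begin{proposition}\label{prop:tree}
For every node $v$ of depth $k\leq H$ there is a random signal at its leaves, whose law is invariant under time shifts by $P_k$, such that in $\eta^v$ the port $v$ is punctual at $0$ with tolerance $10\gamma P_k$ with probability at least $1-\gamma$.
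\end{proposition}
\begin{proof}
At a leaf we prescribe $1$ on $P_H\Z+[0,\ell_H]$ and $0$ otherwise. Now let $k<H$, write $P=P_k$, and give the children of $v$ independent signals with the stated property. Delay the entire signal of the $i$-th subtree by $o_iP+d_i$. Here $o_i$ is uniform on $\{0,\dots,K-1\}$, $d_i$ is uniform on $[-P/50,P/50]$, and all these variables are independent. The undelayed laws are $KP$-periodic, so the delayed laws are $P$-periodic.

The rates do not depend on time. The trajectory of child $i$ in its own volume is therefore a delayed copy of a trajectory that is independent of $(o_i,d_i)$. These objects are independent for different $i$. Call child $i$ \emph{reliable} if its undelayed trajectory is punctual at $0$, $-KP$ and $-2KP$ with tolerance $10\gamma KP=P/1000$. This has probability at least $1-3\gamma$. By Lemma~\ref{lem:local}, we may use these trajectories in place of the inputs of the gate in $\eta^v$.

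For a reliable child, the delays $mP$ in \eqref{eq:gate} put exactly one copy of a blip within $0.021P$ of each of $-P$, $0$ and $P$, and nothing in between. The copy near $0$ has time $\zeta_i=d_i+e_i$, where $|e_i|\leq P/1000$. Both $e_i$ and reliability are independent of $d_i$. Put
\[
Z(t)=\frac1N\#\{i:\ i\text{ is reliable and }\zeta_i\leq t\}.
\]
On $|t|\leq0.019P$ the function $\E Z$ is affine, with slope at least $25(1-3\gamma)/P\geq24/P$. It equals $1/2$ at some $t^*$ with $|t^*|\leq0.002P$. By Hoeffding's inequality and \eqref{eq:constants}, the following hold with probability at least $1-\gamma/2$: at most $4\gamma N$ children are unreliable, and
\[
Z(t^*-\gamma P)\leq\tfrac12-23\gamma,\qquad Z(t^*+\gamma P)\geq\tfrac12+23\gamma.
\]
Whatever the unreliable children do, $X$ then shows $0$ on $[-0.8P,t^*-2\gamma P]$ and on $[0.13P,0.9P]$, and it shows $1$ on $[t^*+2\gamma P,0.07P]$. By Lemma~\ref{lem:cleaner}, the gate emits exactly one blip in $[-0.7P,0.7P]$, within $4\gamma P$ of $t^*$.

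By Corollary~\ref{cor:train} and \eqref{eq:error}, the cable delays all blips by $\Delta+o(P)$ for a deterministic $\Delta$. Advance all signals at the leaves of $v$ by $t^*+\Delta$. The negligible events have total probability below $\gamma/2$, which completes the induction.
\end{proof}

\subsection{Storing the circuit}
It remains to justify the definition of $c^0$ in Section~\ref{sec:dynamics}.

\begin{lemma}\label{lem:store}
There are finite alphabets and rules $\Phi,\Phi'$, not depending on $T$, such that the instruction at $(x,y,z)$ is a fixed function of $\pi(x,y)$ and $\pi'(x,z)$, for patterns $\pi,\pi'$ generated by these rules.
\end{lemma}
\begin{proof}
We build the patterns from finitely many finite-valued components, called \emph{tracks}. Any function of one of $x$, $y$, $x+y$, $x-y$ or $Ax+y$ can serve as a track, since it is constant along a vector of $V$. We call functions of $x$ \emph{column labels} and functions of $y$ \emph{row labels}. In this proof lengths are counted in sites.

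\emph{Step 1: sliding tracks.} Let $x_k$ be the middle column of stage $k+1$, and let $I_k$ be the interval of radius $|x_k|/100$ around it. Since $|x_k|$ grows by a factor larger than $10$, both $x_k+y$ and $x_k-y$ lie in $\bigcup_lI_l$ only if $|y|\leq|x_k|/100$. Using the two diagonal tracks, we can thus write any sequence on this part of the column $x_k$, and a default symbol on the rest. From then on a column label tells the track to copy from $(x-1,y)$, $(x-1,y+1)$ or $(x-1,y-1)$. The sequence then slides up or down as we wish, at speed at most one. We use separate tracks for even and odd $k$. The available height far exceeds the height of the circuit in stage $k$.

\emph{Step 2: the top level.} The gates of a stage are translates of each other. Each is covered by a bounded number of curves that move by at most one row of tiles per column of tiles. One sliding track marks a curve in all gates at once, and a column label gives the type of its tile.

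The cables need two such families of tracks, one for cables that are still descending and one for those that have arrived. A further sliding track marks the heights below a dividing point and selects the family. When a cable arrives, all cables run straight while the dividing point moves past it. Sheets, their slopes and the choices made at junctions are described in the same way. This gives $\pi'$. It also makes the type of each tile of level $j(k)$, with those of its four nearest vertical neighbours, available at any chosen point near its corner.

\emph{Step 3: refinement.} Call this $5$-tuple of types the \emph{code} of a tile. By the construction of the gadgets, the code of a tile is determined by the code of its parent, its place in the parent, and the choice between the two source gadgets. The last two data will be given by column and row labels.

Put $b_l=MA^{l-1}$, a power of $A$. An \emph{$l$-row} has $y\equiv-b_l$ modulo $MA^l$, and an \emph{$l$-column} has $x\equiv-b_l$ modulo $MB^l$. Rows of different levels are distinct, and so are columns. The \emph{anchor} of a level-$l$ tile is its lower left corner minus $(b_l,b_l)$. Anchors are exactly the crossings of $l$-columns with $l$-rows.

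At the crossing of an $l$-column with an $l'$-row, the last non-zero base-$A$ digit of $x+y$ is $A-2$ if $l'=l$, and $A-1$ otherwise. That of $Ax+y$ is $A-2$ exactly if $l'=l+1$. So both kinds of crossing can be recognised from finitely many tracks.

We add a horizontal track that copies from the left and a vertical track that copies from below, with three exceptions.
\begin{itemize}
\item At the anchor of a top-level tile, the horizontal track takes the code from Step~2.
\item Where an $l$-column crosses an $(l+1)$-row, the vertical track takes the value of the horizontal track.
\item At the anchor of a lower-level tile, the horizontal track takes the code computed from the vertical track and the labels.
\end{itemize}
The anchors of the children of a tile lie strictly between its own anchor and the next anchors of its level, in both directions. By downward induction on the level, every anchor receives the code of its tile.

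A last track copies the horizontal track upwards from each $0$-row. Translate all tracks by $(M/A,M/A)$. Each site now knows the code of its level-$0$ tile and, from labels, its coordinates modulo $M$. These determine its planar instruction. If $d>3$, one more constant track says whether the slice carries the circuit or is blank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The rates $c^0$ do not depend on $T$, by Lemma~\ref{lem:store}. Given $r$, choose $\delta$ so small that \eqref{eq:irregular} holds. Take $T_0$ so large that all the estimates above hold from generation $k_0$ on.

Let $G_H$ be a large box that contains the volume of the root and whose left side is the cut at depth $H$. We choose these boxes to exhaust $\Z^d$. Let $\eta^H$ be the trajectory with volume $G_H$ and with the signals that Proposition~\ref{prop:tree} gives for the root. Its law is $T$-periodic. By Lemma~\ref{lem:local}, with probability at least $0.95$ the root carries a train and is punctual at $0$ and $T$ with tolerance $T/100$. Let $E$ be the event that the final stretcher $\St_{T/10}$ decodes to $1$. It is a local event that does not depend on $H$, and it satisfies \eqref{eq:contrast}. Proposition~\ref{prop:limit} completes the proof.
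\end{proof}

\section{Proof of Theorem~\ref{thm:plane}}\label{sec:plane}
Fix $\beta>0$ so small that \eqref{eq:irregular} holds. The rates of Section~\ref{sec:dynamics} are then bounded, at least $\beta$, of range one and of finitely many kinds. We have to design the circuit.

At distance $W$ from the origin there is room for about $W$ cables, each with timing error about $W^{1/2}$. Averaging over them leaves an error of order one on every scale, which is just too much. The additional gain comes from the independence of successive blips in Proposition~\ref{prop:cable}.

Put $\sigma=10^{-3}$, $W_k=2^{k^2}$, $N_k=W_{k+1}/W_k$ and $b_k=W_k^{1/2-\sigma}$. Let $P_k$, $\theta_k$ and $J_k$ be the least powers of two above
\[
W_k^{1/2+3\sigma},\qquad W_k^{1/2-2\sigma}\qquad\text{and}\qquad W_k^{4\sigma},
\]
respectively. We drop the index $k$ from $W,P,\theta,J$. The quantities $N_k$, $P_{k+1}/P$ and $e^{o(k)}$ are all $W^{o(1)}$. Fix a large $k_0$. Stage $k\geq k_0$ has $W/W_{k_0}$ gates, made of tiles of level $j(k)$. Each is fed through cables by $N_k$ gates of stage $k+1$. We first describe a gate.

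\subsection{Tuned delays}
Consider cables with $m_1=JP_{k+1}$ repeaters. Their length is $W^{1/2+7\sigma+o(1)}$. By Corollary~\ref{cor:train}, each has a nominal delay, from which the actual delays differ by at most $W^{1/3}$.

Make one repeater slow. Applying the corollary also to the unchanged pieces before and after it, we see that the nominal delay changes by $O(W^{1/3})=o(\theta)$. With no slow repeaters the nominal delay is below $7L\ell_km_1$, and with only slow ones it is above $18L\ell_km_1$. Put $\Delta_0=10L\ell_km_1$. Changing one repeater at a time, we find for every $0\leq m<m_1/\theta$ a cable with delay $\Delta_0+m\theta+o(\theta)$.

\subsection{The gate}
Each input $i$ is copied to all these cables, and each cable ends in $\St_{2\theta}$. We call the resulting signal the \emph{tap} $(i,m)$. There are $W^{9\sigma+o(1)}$ taps. The copying is done by a branching network of repeaters of length $W^{9\sigma+o(1)}$, which contributes $o(\theta)$ to the delays.

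At local time $\Delta_0+s$, define the \emph{age} of an input blip with time $t$ to be $s-t$. Tap $(i,m)$ shows $1$ if input $i$ has a blip with age in $[(m+\frac14)\theta,(m+\frac74)\theta]$. It shows $0$ if no blip of input $i$ has age in $[(m-\frac14)\theta,(m+\frac94)\theta]$.

Put $I=P/\theta$ and write $m=aI+l$ with $0\leq l<I$. Define
\[
Y_{i,a,l}=\bigvee_{l\leq l'<I}\operatorname{tap}(i,aI+l'),\qquad\Sigma=\sum_{i,a}\sum_{l=1}^{I-1}Y_{i,a,l}.
\]
Let $Y^*$ be the disjunction of all taps with $l\notin[I/4,3I/4]$. The gate applies $\Cl_{100\theta}$ to
\begin{equation}\label{eq:filter}
\mathbf 1\{\Sigma\geq N_kJI/2\}\wedge\neg\mathbf 1\{\Sigma\geq N_kJ(I/2+10)\}\wedge\neg Y^*.
\end{equation}
The two thresholds are read off a sorting network of AND and OR gates. This Boolean part has length and height at most $W^{0.03}$, so it blurs times by $o(\theta)$.

\begin{lemma}\label{lem:filter}
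Suppose that during $[-W,W]$ input $i$ is a train with blips at the times
\[
pP_{k+1}+o_iP+\zeta_{i,p},\qquad p\in\Z,
\]
where $o_i$ is an integer and $|\zeta_{i,p}|\leq W^{1/2+\sigma}$. For each $i$ take the $J$ largest $p$ with $pP_{k+1}+o_iP\leq0$, and let $\bar\zeta$ be the average of these $N_kJ$ errors. Then, outside a negligible event, the gate emits exactly one blip in $\Delta_0+[0,P]$, and its time is within $20\theta$ of $\Delta_0+P/2+\bar\zeta$.
\end{lemma}
\begin{proof}
Consider local time $\Delta_0+s$. If $s$ is within $P/8$ of $0$ or of $P$, then $Y^*$ shows $1$, so \eqref{eq:filter} shows $0$.

Let $P/8\leq s\leq7P/8$. The taps see exactly the $N_kJ$ chosen blips, each in a different block $(i,a)$. The age of such a blip is $s-\zeta_{i,p}$ modulo $P$. In its block, the number of $Y_{i,a,l}$ that show $1$ and the number that are active are both within $2$ of $(s-\zeta_{i,p})/\theta$. The other blocks show $0$. So both counts for $\Sigma$ are within $2N_kJ$ of $N_kJ(s-\bar\zeta)/\theta$. Moreover, $Y^*$ shows $0$ for $s$ near $P/2$. Hence \eqref{eq:filter} is active only if $(s-P/2-\bar\zeta)/\theta$ lies in $[-3,13]$, and it shows $1$ if this number lies in $[3,7]$. Lemma~\ref{lem:cleaner} finishes the proof.
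\end{proof}

\subsection{The layout}
A gate fits into a rectangle of length $W^{0.51}$ and height $W^{0.04}$. Parallel cables are kept at least $w_k$ apart. Moving a family of cables by at most $D$ rows, without changing their order, takes length $DW^{o(1)}$.

Divide the gates of stage $k$ into consecutive groups of at most $W^{1/4}$, and give each group a horizontal band of height $W^{1/4+o(1)}$. Within a band, place the gates one after another from left to right, while the other cables of the band pass above and below. This takes length at most $W^{0.77}$. Spreading the incoming cables over the bands, and collecting the outgoing ones, takes length $W^{1+o(1)}$. So the stage has length and height at most $W^{1+o(1)}$.

Where the level drops between two stages, keep the first line of each port and apply $\Cl_{L\ell_{k+1}}$. This turns each blip into one blip of the lower level and moves it by $e^{o(k)}$. The connection from a gate to its parent has length at most $W^{1+o(1)}$. As before, we append $\St_{T/10}$ to the root, where $T=P_{k_0}$.

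\subsection{The induction}
Fix $H>k_0$ and prescribe the outputs of the gates of stage $H$, the leaves. Since marks read no other sites, the output of a gate depends only on the noise and the leaf signals of its own subtree.

\begin{proposition}\label{prop:plane}
For every gate of stage $k\leq H$ there is a random signal at its leaves, whose law is invariant under time shifts by $P_k$, such that its output is punctual at $0$ with tolerance $b_k$ with probability at least $1-e^{-k^4}$.
\end{proposition}
\begin{proof}
The leaves are treated as in Proposition~\ref{prop:tree}. Let $k<H$ and give the children independent signals with the stated property. If child $i$ is punctual at $pP_{k+1}$, let $pP_{k+1}+e_{i,p}$ be the time of its blip. Otherwise put $e_{i,p}=0$. Then $|e_{i,p}|\leq b_{k+1}$, the mean $\bar e_i=\E e_{i,p}$ does not depend on $p$, and the sequences are independent for different $i$. All children are punctual for all $|p|\leq W^2$, except with probability
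\[
3N_kW^2e^{-(k+1)^4}\leq\tfrac12e^{-k^4}.
\]

Cut the connection from child $i$ into at most $W^{1+o(1)}/P$ segments of length at most $P/100$. Let $\Delta_i$ be the sum of their constants from Proposition~\ref{prop:cable}. Delay the signal of the $i$-th subtree by $o_iP-\bar e_i-\Delta_i$, where the $o_i$ are independent and uniform on $\{0,\dots,P_{k+1}/P-1\}$. This makes its law $P$-periodic. We now condition on the $o_i$.

Apply Proposition~\ref{prop:cable} to each segment $a$ and each blip $p$, with a deterministic window around the nominal arrival time. (A remainder shorter than $P/200$ is joined to the neighbouring segment, and we arrange that each of the two cables in a connection has length at least $P$.) The resulting variables $\xi_{i,p,a}$ are independent and centred. Outside a negligible event they are bounded by $P^{1/2}W^{o(1)}$. By Hoeffding's inequality for the truncated variables, all their partial sums over $a$ are at most $W^{1/2+o(1)}=o(P)$. By induction along the segments, each blip stays in its windows. It reaches the gate at time $pP_{k+1}+o_iP+\zeta_{i,p}$, where
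\[
\Big|\zeta_{i,p}-(e_{i,p}-\bar e_i)-\sum_a\xi_{i,p,a}\Big|\leq W^{1+o(1)}/P=W^{1/2-3\sigma+o(1)}.
\]
In particular, Lemma~\ref{lem:filter} applies.

To bound $\bar\zeta$, apply Hoeffding's inequality over $i$ to the terms $e_{i,p}-\bar e_i$, and over $(i,p,a)$ to the terms $\xi_{i,p,a}$. Outside a negligible event,
\[
|\bar\zeta|\leq\frac{k^3b_{k+1}}{\sqrt{N_k}}+\frac{W^{1/2+o(1)}}{\sqrt J}+W^{1/2-3\sigma+o(1)}
\leq k^3N_k^{-\sigma}b_k+W^{1/2-2\sigma+o(1)}=o(b_k).
\]
Also $\theta=o(b_k)$. Advancing all leaf signals by $\Delta_0+P/2$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The circuit does not depend on $H$. Let $G_H$ be a large box from which the sites of the leaves are removed, chosen so that each site lies in all but finitely many $G_H$. Use the signals that Proposition~\ref{prop:plane} gives for the root. As in the proof of Theorem~\ref{thm:stable}, the event that the final stretcher decodes to $1$ satisfies \eqref{eq:contrast}. Proposition~\ref{prop:limit} yields an orbit of minimal period $T=P_{k_0}$.
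\end{proof}

\begin{thebibliography}{GMSB93}

\bibitem[BGH90]{BGH90} C.~H. Bennett, G.~Grinstein, Y.~He, C.~Jayaprakash and D.~Mukamel. Stability of temporally periodic states of classical many-body systems. \emph{Phys. Rev. A} 41 (1990).

\bibitem[BGP89]{BGP89} P.~Berman, J.~A. Garay and K.~J. Perry. Towards optimal distributed consensus. In \emph{30th Annual Symposium on Foundations of Computer Science}, 1989.

\bibitem[Cir78]{Cir78} B.~S. Cirel'son. Reliable storage of information in a system of unreliable components with local interactions. In \emph{Locally Interacting Systems and Their Application in Biology}, Lecture Notes in Math. 653, Springer, 1978.

\bibitem[Eic65]{Eic65} E.~B. Eichelberger. Hazard detection in combinational and sequential switching circuits. \emph{IBM J. Res. Develop.} 9 (1965).

\bibitem[G\'ac01]{Gac01} P.~G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).

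\bibitem[GR88]{GR88} P.~G\'acs and J.~Reif. A simple three-dimensional real-time reliable cellular array. \emph{J. Comput. System Sci.} 36 (1988).

\bibitem[GMSB93]{GMSB93} G.~Grinstein, D.~Mukamel, R.~Seidin and C.~H. Bennett. Temporally periodic phases and kinetic roughening. \emph{Phys. Rev. Lett.} 70 (1993).

\bibitem[JK14]{JK14} B.~Jahnel and C.~K\"ulske. A class of nonergodic interacting particle systems with unique invariant measure. \emph{Ann. Appl. Probab.} 24 (2014).

\bibitem[JK25]{JK25} B.~Jahnel and J.~K\"oppl. On the long-time behaviour of reversible interacting particle systems in one and two dimensions. \emph{Probab. Math. Phys.} 6 (2025), 479--503.

\bibitem[KJ25]{KJ25} J.~K\"oppl and B.~Jahnel. Time-periodic behaviour in one- and two-dimensional interacting particle systems. arXiv:2402.12300.

\bibitem[K\"op26]{Kop26} J.~K\"oppl. On the absence of time-translation symmetry breaking in some non-reversible interacting particle systems. arXiv preprint, February 2026.

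\bibitem[Lig05]{Lig05} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 2005.

\bibitem[MZYZ23]{MZYZ23} F.~Machado, Q.~Zhuang, N.~Y. Yao and M.~P. Zaletel. Absolutely stable time crystals at finite temperature. \emph{Phys. Rev. Lett.} 131 (2023). arXiv:2110.00585.

\bibitem[MS11]{MS11} C.~Maes and S.~Shlosman. Rotating states in driven clock- and XY-models. \emph{J. Stat. Phys.} 144 (2011).

\bibitem[MT26]{MT26} I.~Marcovici and S.~Taati. Positive-rate PCA and IPS with stationary Bernoulli measures are rapidly forgetful. arXiv:2605.16904.

\bibitem[Mou95]{Mou95} T.~S. Mountford. A coupling of infinite particle systems. \emph{J. Math. Kyoto Univ.} 35 (1995).

\bibitem[Moz89]{Moz89} S.~Mozes. Tilings, substitution systems and dynamical systems generated by them. \emph{J. Analyse Math.} 53 (1989).

\bibitem[vN56]{vN56} J.~von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In \emph{Automata Studies}, Princeton University Press, 1956.

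\bibitem[RV96]{RV96} A.~F. Ram\'irez and S.~R.~S. Varadhan. Relative entropy and mixing properties of interacting particle systems. \emph{J. Math. Kyoto Univ.} 36 (1996).

\bibitem[Swa17]{Swa17} J.~M. Swart. \emph{A Course in Interacting Particle Systems}. arXiv:1703.10007.

\bibitem[SST22]{SST} J.~M. Swart, R.~Szab\'o and C.~Toninelli. Peierls bounds from Toom contours. arXiv:2202.10999.

\bibitem[Too80]{Too80} A.~L. Toom. Stable and attractive trajectories in multicomponent systems. In \emph{Multicomponent Random Systems}, Dekker, 1980, 549--575.

\bibitem[WY26]{WY26} X.~Wu and M.~Yang. Synchronization and phase transition of two-dimensional self-rotating clock models. arXiv:2601.22840.

\end{thebibliography}
\end{document}
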